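\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,stmaryrd,enumitem}
\newtheorem{thm}{Theorem}
\setlist[enumerate]{label = (\alph*)}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator\coker{coker}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Tor{Tor}

\newcommand\inv{^{-1}}
\newcommand\iso{\cong}
\newcommand\kk{\Bbbk}
\newcommand\cO{\mathcal O}
\newcommand\FF{\mathbb F}
\newcommand\NN{\mathbb N}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\fg{\mathfrak g}
\newcommand\fm{\mathfrak m}
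\newcommand\fn{\mathfrak n}
\newcommand\bA{\overline{A}}
\newcommand\bM{\overline{M}}
\newcommand\bP{\overline{P}}
\newcommand\ps[1]{\llbracket #1 \rrbracket}

\begin{document}

\addtocontents{toc}{\setcounter{tocdepth}{1}}

\title[Factoriality of noncommutative regular rings]{Normal elements and factoriality of noncommutative regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a noncommutative Auslander-Buchsbaum theorem. If the maximal ideal of a noetherian local ring is generated by a regular normalizing sequence, then every reflexive two-sided ideal is generated by one normal element. The same holds for the Iwasawa algebras of every torsion-free compact $p$-adic analytic group, and for every filtered or formal quantization of a polynomial Poisson algebra, in any characteristic. The main step shows that the normal element which a reflexive ideal determines in a semiclassical limit can always be lifted. As an application, the center of the enveloping algebra of a finite dimensional perfect Lie algebra in positive characteristic is a unique factorization domain.
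\end{abstract}

\maketitle

\section*{Introduction}

Unique factorization was among the first ring-theoretic properties to be established by homological methods. A commutative noetherian normal domain has unique factorization exactly when its reflexive ideals are principal, and free resolutions give access to this condition. The outcome was the following theorem of 1959 \cite{AuBu}.

\begin{thm}[{\bf Auslander-Buchsbaum Theorem}]
A commutative regular local ring is a unique factorization domain.
\end{thm}

The hypothesis and the conclusion both have established noncommutative versions. Following Walker \cite{Wa}, a noetherian local ring is \emph{regular} if its maximal ideal is generated by a regular normalizing sequence. Unique factorization in terms of normal elements was introduced by Chatters and Jordan \cite{Ch,CJ}. Stafford \cite{St} showed that a large class of regular rings are maximal orders, so that their reflexive ideals factor uniquely into primes. The remaining problem is whether these ideals are principal.

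\begin{definition}[Factoriality]\label{def.fact}
A noetherian domain is \emph{factorial} if the bidual of each nonzero two-sided ideal, taken on either side, is generated by a normal element. Equivalently, it is a maximal order whose reflexive ideals are generated by normal elements.
\end{definition}

The commutative proof applies to every reflexive module of rank one, and so it cannot be copied: noncommutative regular local rings can have reflexive one-sided ideals that are not principal (see Vogel's appendix to \cite{Ve2}).

The problem is of particular interest for Iwasawa algebras, where reflexive ideals serve as the characteristic ideals of Coates, Schneider, and Sujatha \cite{CSS}; see the survey \cite{ABr1}. Earlier answers treat families in which the ideals can be located explicitly. Venjakob \cite{Ve2} proved unique factorization for $\FF_p\ps{\ZZ_p\rtimes\ZZ_p}$. Ardakov, Wei, and Zhang \cite{AWZ1,AWZ2} showed that $\FF_p\ps{G}$ has no nontrivial reflexive ideals when $G$ is a congruence subgroup of a Chevalley group and $p\geq 5$. Ardakov treated products of split semisimple groups with $\ZZ_p$ \cite{Ar1} and nilpotent groups in characteristic $p$ \cite{Ar2}. Among other regular local rings, Letzter and Wang \cite{LW} proved unique factorization for suitably generic $q$-commutative power series rings. We settle the problem for all regular local rings and for the Iwasawa algebras of all torsion-free groups.

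\begin{thm}[Theorem \ref{thm.local}]\label{thm.A}
Every noncommutative regular local ring is factorial.
\end{thm}

\begin{thm}[Theorem \ref{thm.iwasawa}]\label{thm.B}
Let $G$ be a torsion-free compact $p$-adic analytic group. Let $\cO$ be the ring of integers of a finite extension of $\QQ_p$, with residue field $k$. Then $k\ps{G}$ and $\cO\ps{G}$ are factorial.
\end{thm}

One motivation for the problem comes from the invariant theory of Poisson algebras. Gaddis, Veerapen, and Wang \cite[Lemma 2.2]{GVW} observe that a phenomenon of codimension one, in their case a reflection, forces the existence of a Poisson normal element, and they then compute modulo that element. A reflexive ideal $P$ of a quantization is also a phenomenon of codimension one. Its image in the semiclassical limit has the form $fJ$, where $f$ is Poisson normal and the ideal $J$ has codimension at least two. In \cite{GVW}, and earlier in \cite{AWZ1}, the scarcity of Poisson normal elements is used to prove nonexistence results. We go in the other direction and show that $f$ always lifts to a generator of $P$.

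Section \ref{sec.bg} collects the background. In Section \ref{sec.adm} we isolate a class of Auslander regular domains, called admissible, and study the self-extensions of their ideals. In Section \ref{sec.lift} we show that a codimension two component of $J$ would produce more self-extensions than $P$ can have. Once there is no such component, the obstruction to lifting $f$ vanishes. The limit need not be commutative, so the result can be iterated.

\begin{thm}[Theorem \ref{thm.lift}]
Let $A$ be an Auslander regular ring and let $z$ be a regular normal element in its Jacobson radical. If $A/zA$ is admissible and factorial, then so is $A$.
\end{thm}

Several steps have classical models. The vanishing of the obstruction in codimension three imitates Grothendieck's Lefschetz theorem for Picard groups \cite[Exp.~XI]{SGA2}. Proposition \ref{prop.maxorder} is a version of Stafford's theorem \cite{St}. Propositions \ref{prop.ext} and \ref{prop.rigid} adapt commutative arguments of Auslander \cite{Au} and Jothilingam \cite{Jo}.

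In Section \ref{sec.quant} we apply the lifting theorem to quantizations over an arbitrary field $\kk$.

\begin{thm}
The following algebras are factorial.
\begin{enumerate}
\item (Corollary \ref{cor.quant}) Every filtered or formal quantization of a Poisson structure on $\kk[x_1,\hdots,x_n]$.
\item (Corollary \ref{cor.env}) The enveloping algebra of every finite dimensional Lie algebra.
\item (Corollary \ref{cor.skew}) Every filtered deformation of a skew polynomial ring, including the quantum matrix algebras at roots of unity.
\end{enumerate}
\end{thm}

Part (b) is due to Moeglin \cite{Mo} in characteristic zero. In positive characteristic, factoriality of enveloping algebras and their centers has been studied for nilpotent, solvable, and reductive Lie algebras \cite{Bra,BV,Ta}. Unique factorization for quantum matrices with generic parameter is due to Launois, Lenagan, and Rigal \cite{LLR}.

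Theorem \ref{thm.B} is proved in Section \ref{sec.iwasawa}. It needs a second argument, since the graded rings attached to a general $G$ need not be domains. Section \ref{sec.rm} returns to reflections and discusses the hypotheses. In particular, we do not decide whether finite global dimension alone makes a local ring factorial.

\tableofcontents

\section{Background on grade and reflexive ideals}\label{sec.bg}

Rings are noetherian on both sides and ideals are two-sided. Modules are finitely generated, except in the proof of Lemma \ref{lem.torrigid}. We write $J(A)$ for the Jacobson radical and call $A$ \emph{local} if $A/J(A)$ is a division ring. An element $z$ is \emph{normal} if $zA=Az$ and \emph{regular} if it is not a zero divisor. A \emph{twist} of a module is obtained by composing the action with an automorphism of the ring.

Sections \ref{sec.bg}--\ref{sec.lift} apply equally to $\ZZ$-graded rings. In that setting modules, ideals, and resolutions are graded, normal elements are homogeneous, and $J(A)$ is the graded Jacobson radical. Auslander regularity and the lengths $\ell_c$ below always refer to the underlying ungraded ring.

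\subsection{Auslander regular rings}
The \emph{grade} of a left or right $A$-module $M$ is
\[ j(M)=j_A(M)=\inf\{i : \Ext^i_A(M,A)\neq 0\},\]
with $j(0)=\infty$. The ring $A$ is \emph{Auslander regular} if it has finite global dimension and, for all $M$ and $i$, every submodule of $\Ext^i_A(M,A)$ has grade at least $i$. The next lemma is standard; see \cite{Bj}, \cite{Lev}, and \cite[\S 2]{YZ}.

\begin{lemma}\label{lem.grade}
Let $A$ be Auslander regular.
\begin{enumerate}
\item If $0\to M'\to M\to M''\to 0$ is exact, then $j(M)=\min\{j(M'),j(M'')\}$.
\item In the quotient category of modules of grade $\geq c$ by modules of grade $\geq c+1$, every object has finite length. The functor $\Ext^c_A(-,A)$ induces a duality between the left and right versions of this category.
\end{enumerate}
\end{lemma}

For $j(M)\geq c$, let $\ell_c(M)$ be the length of $M$ in this quotient category. It is additive on exact sequences, it is unchanged by twisting, and it vanishes exactly when $j(M)>c$. Moreover,
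\begin{equation}\label{eq.dual}
\ell_c(\Ext^c_A(M,A))=\ell_c(M).
\end{equation}

An exhaustive filtration $\{F_nA\}_{n\in\ZZ}$ is \emph{Zariskian} if the Rees ring $\widetilde A=\bigoplus_n (F_nA)z^n$ is noetherian and the central element $z$ lies in its graded Jacobson radical. A complete filtration with $\gr A$ noetherian is Zariskian \cite[Ch.~II]{LVO}, and $\NN$-filtrations are complete. We use the following permanence results \cite{Bj,Ek}, \cite[Ch.~III]{LVO}.

\begin{lemma}\label{lem.perm}
\begin{enumerate}
\item Division rings are Auslander regular. If $A$ is Auslander regular, then so is $A[x;\sigma]$ for every automorphism $\sigma$.
\item Suppose $A$ has a Zariskian filtration with $\gr A$ Auslander regular. Then $A$ and $\widetilde A$ are Auslander regular, and $j_A(M)=j_{\gr A}(\gr M)$ for every module $M$ with a good filtration.
\item Let $A$ be ungraded and let $z\in J(A)$ be regular and normal. If $A/zA$ is Auslander regular, then so is $A$.
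\end{enumerate}
\end{lemma}

Part (c) follows from the other two, because the $z$-adic filtration is Zariskian with graded ring of the form $(A/zA)[x;\sigma]$.

\subsection{Reflexive ideals}
Let $A$ be a domain with quotient division ring $Q$, and let $I$ be a nonzero ideal. Unless we say otherwise, $\Hom$ and $\Ext$ with first argument $I$ are taken over \emph{right} modules. When the second argument is a bimodule, the result is a \emph{left} module. We identify
\[ I^*=\Hom_A(I,A)=\{q\in Q: qI\subset A\},\qquad I^{**}=\{q\in Q: I^*q\subset A\}.\]
Then $I^{**}$ is a reflexive ideal containing $I$. Set $O_l(I)=\Hom_A(I,I)=\{q : qI\subset I\}$ and $O_r(I)=\{q: Iq\subset I\}$. The domain $A$ is a \emph{maximal order} if $O_l(I)=O_r(I)=A$ for all such $I$.

\begin{lemma}\label{lem.sides}
Let $I$ be a nonzero ideal of a maximal order $A$. Then the left and right duals of $I$ coincide, as do the left and right biduals. If $I=uA$, then $u$ is normal.
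\end{lemma}
\begin{proof}
If $qI\subset A$, then $IqI\subset I$ and so $Iq\subset A$. By symmetry the duals coincide, and $II^*$ is an ideal. If $I^*q\subset A$, then $(II^*)(qI^*)\subset II^*$ and so $qI^*\subset A$. By symmetry the biduals coincide. Finally, $O_l(uA)=uAu\inv$.
\end{proof}

In a maximal order, the reflexive ideals form a free commutative monoid on the reflexive primes under the product $(II')^{**}$ \cite[Ch.~5]{MR}. Thus in a factorial domain every nonzero normal element is a unit times a product of normal elements that generate prime ideals, uniquely up to order and units.

\subsection{Reduction modulo a normal element}
Let $z$ be regular and normal, and put $\bA=A/zA$. If $z$ acts injectively on a left module $N$, then a free resolution of $N$ reduces to a free resolution of $N/zN$. Hence, for $\bA$-modules $X$ and $Y$,
\begin{equation}\label{eq.change}
\Ext^i_A(N,X)\iso\Ext^i_{\bA}(N/zN,X),\qquad \Tor_i^A(Y,N)\iso\Tor_i^{\bA}(Y,N/zN).
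\end{equation}
The same holds with the sides interchanged.

\begin{lemma}\label{lem.modz}
Suppose that $z\in J(A)$ and that $A$ and $\bA$ are Auslander regular. Let $N$ be a left $A$-module.
\begin{enumerate}
\item If $zN=0$, then $j_A(N)=j_{\bA}(N)+1$.
\item If $z$ acts injectively on $N$, then $j_A(N/zN)\geq j_A(N)+1$.
\item In all cases, $j_A(N)\geq j_A(N/zN)-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) This is the Rees lemma. It follows from the change of rings spectral sequence, since $\Ext^i_A(\bA,A)$ is a twist of $\bA$ for $i=1$ and is zero otherwise.

(b) Assume $N\neq 0$ and put $c=j_A(N)$. The submodule $zN$ is a twist of $N$, so $\ell_c(N/zN)=0$.

(c) Suppose first that $z$ acts injectively. By \eqref{eq.change}, $\Ext^i_A(N,A)/\Ext^i_A(N,A)z$ embeds in $\Ext^i_{\bA}(N/zN,\bA)$. Nakayama's lemma gives $j_A(N)\geq j_{\bA}(N/zN)$, and (a) applies.

In general, let $T\subset N$ be the submodule of elements killed by a power of $z$. The first case gives $j_A(N/T)\geq j_A(N/zN)-1$. The module $T$ has a finite filtration by twists of quotients of $T/zT$, and $T/zT$ embeds in $N/zN$. So $j_A(T)\geq j_A(N/zN)$.
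\end{proof}

\section{Admissible rings}\label{sec.adm}

In this section we prove two facts about self-extensions of ideals. A reflexive ideal has none (Proposition \ref{prop.ext}), while an ideal of grade two has many (Proposition \ref{prop.codim2}). In the commutative case one would localize. The following condition replaces localization; it is a derived form of ideal invariance (compare \cite[Ch.~6]{MR}).

\begin{definition}
Let $A$ be Auslander regular. An $A$-bimodule $M$, finitely generated on each side, \emph{preserves grade} if
\[ j(\Tor_i^A(M,N))\geq j(N)\]
for all left modules $N$ and all $i\geq 0$. We call $A$ \emph{admissible} if it is an Auslander regular domain, its projective modules are stably free, and every factor ring preserves grade, both for $A$ and for $A^{\mathrm{op}}$.
\end{definition}

By Lemma \ref{lem.grade}(a), if two terms of a short exact sequence of bimodules preserve grade, then so does the third. So over an admissible ring, $I'/I$ preserves grade for all ideals $I\subset I'$. Also, every module over an admissible ring has a finite free resolution.

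\begin{example}\label{ex.poly}
A division ring is admissible and factorial. So is $\kk[x_1,\hdots,x_n]$, either ungraded or graded with homogeneous variables. Indeed, projective modules are stably free by Hilbert's syzygy theorem. The grade of a module is the codimension of its support, and the support of $\Tor_i(A/I,N)$ lies in that of $N$.
\end{example}

For the rest of this section, $A$ is admissible.

\begin{lemma}\label{lem.est}
Let $I$ and $I'$ be nonzero ideals of $A$ and let $i\geq 1$.
\begin{enumerate}
\item The modules $\Ext^i_A(I,I')$ and $\Ext^i_A(I,A/I)$ have grade at least $i+1$.
\item If $I$ is reflexive, then $\Ext^i_A(I,I')$ has grade at least $i+2$.
\item If the left module $A/I$ has grade at least $c$, then
\[ \sum_{m\geq 0}(-1)^m\ell_c(\Ext^m_A(I,A/I))=\ell_c({}_A(A/I)).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_\bullet\to I$ be a finite free resolution of right modules.

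For (a) and (b), put $e=2$ if $I$ is reflexive and $e=1$ otherwise. Then $I$ is an $e$th syzygy, so $j(\Ext^b_A(I,A))\geq b+e$ for $b\geq 1$. The identification $\Hom_A(F_\bullet,I')=I'\otimes_A F_\bullet^*$ gives a spectral sequence of left modules
\[ \Tor_a^A(I',\Ext^b_A(I,A))\Longrightarrow \Ext^{b-a}_A(I,I').\]
The terms contributing to $\Ext^i$ have $b\geq i$, and $I'$ preserves grade. Hence $j(\Ext^i_A(I,I'))\geq i+e$. The claim for $A/I$ follows from the exact sequence
\begin{equation}\label{eq.les}
\Ext^i_A(I,I)\to\Ext^i_A(I,A)\to\Ext^i_A(I,A/I)\to\Ext^{i+1}_A(I,I).
\end{equation}

For (c), the terms of $\Hom_A(F_\bullet,A/I)$ are direct sums of copies of ${}_A(A/I)$. The alternating sum of the ranks of the $F_m$ is the rank of $I$, which is $1$.
\end{proof}

\begin{proposition}\label{prop.maxorder}
The ring $A$ is a maximal order.
\end{proposition}
\begin{proof}
Let $I$ be a nonzero ideal. The bimodule $A/I$ is torsion on both sides, so $\lambda=\ell_1({}_A(A/I))$ and $\rho=\ell_1((A/I)_A)$ are defined. Consider the exact sequence
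\[ 0\to O_l(I)/A\to I^*/A\to \Hom_A(I,A/I)\to\Ext^1_A(I,I).\]
Since $I^*/A\iso\Ext^1_A(A/I,A)$, equation \eqref{eq.dual} gives $\ell_1(I^*/A)=\rho$. By Lemma \ref{lem.est}(a) and (c), $\ell_1$ vanishes on the last term and equals $\lambda$ on the term before it. Thus $\ell_1(O_l(I)/A)=\rho-\lambda$. By symmetry $\ell_1(O_r(I)/A)=\lambda-\rho$, so both are zero.

It follows that $\Ext^1_A(O_l(I)/A,A)=0$, so $A$ is a direct summand of the left module $O_l(I)$. This module is torsion-free of rank one, whence $O_l(I)=A$. Similarly $O_r(I)=A$.
\end{proof}

\begin{proposition}\label{prop.ext}
If $P$ is a nonzero reflexive ideal of $A$, then $\Ext^1_A(P,P)=0$.
\end{proposition}
\begin{proof}
Put $T=\Ext^1_A(P,P)$, so that $j(T)\geq 3$ by Lemma \ref{lem.est}(b). Choose an exact sequence of right modules $0\to K\to A^b\to P\to 0$. Since $\Hom_A(P,P)=A$, we obtain exact sequences of left modules
\[ 0\to A\to P^{\oplus b}\to C\to 0,\qquad 0\to C\to\Hom_A(K,P)\to T\to 0.\]
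By Lemma \ref{lem.sides}, $P$ is also reflexive on the left, so there is an exact sequence of left modules $0\to P\to A^r\to A^s$. As $j(T)\geq 2$, this gives $\Ext^1_A(T,P)=0$. We also have $\Ext^2_A(T,A)=0$. Therefore $\Ext^1_A(T,C)=0$, and $T$ is a direct summand of $\Hom_A(K,P)$. The latter embeds in a free module, while $\Hom_A(T,A)=0$. So $T=0$.
\end{proof}

\begin{proposition}\label{prop.codim2}
Let $J$ be a nonzero ideal of $A$ with $J^*=A$. If $\Ext^1_A(J,J)$ has grade at least $3$, then $\Ext^1_A(J,A)=0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem.sides} the left dual of $J$ is also $A$. So $A/J$ has grade at least $2$ on both sides. By Lemma \ref{lem.est}(a), $\ell_2$ vanishes on $\Ext^m_A(J,A/J)$ for $m\geq 2$. Lemma \ref{lem.est}(c) therefore reads
\[ \ell_2(\Hom_A(J,A/J))=\ell_2({}_A(A/J))+\ell_2(\Ext^1_A(J,A/J)).\]
Since $\Hom_A(J,J)=\Hom_A(J,A)$, the module $\Hom_A(J,A/J)$ embeds in $\Ext^1_A(J,J)$. The left side is thus zero, and so is each term on the right.

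Now \eqref{eq.les} shows that $\ell_2$ vanishes on $\Ext^1_A(J,A)\iso\Ext^2_A(A/J,A)$. By \eqref{eq.dual}, the right module $A/J$ has grade at least $3$. That is, $\Ext^2_A(A/J,A)=0$.
\end{proof}

\section{Auslander-Buchsbaum theorem for regular local rings}\label{sec.lift}

Until the end of the proof of Theorem \ref{thm.lift}, we assume that $A$ is Auslander regular, that $z\in J(A)$ is regular and normal, and that $\bA=A/zA$ is admissible.

\begin{lemma}\label{lem.admlift}
The ring $A$ is admissible.
\end{lemma}
\begin{proof}
The ideal $K=\bigcap_m z^mA$ satisfies $K=zK$, so $K=0$. Every nonzero element therefore has the form $z^ma$ with $a\notin zA$, and it follows that $A$ is a domain. By Nakayama's lemma, projective modules with isomorphic reductions modulo $z$ are isomorphic. So projective $A$-modules are stably free. By symmetry, it remains to show that each factor ring $M=A/I$ preserves grade. Let $N$ be a left module.

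\noindent\textbf{Step 1:} Every subquotient bimodule $L$ of $A/z^mA$ preserves grade. The layers $z^iA/z^{i+1}A$ are copies of $\bA$ with the left action twisted. After filtering $L$ and twisting, we may assume that $L$ is a subquotient of $\bA$. Consider the spectral sequence
\[ \Tor_a^{\bA}(L,\Tor_b^A(\bA,N))\Longrightarrow\Tor^A_{a+b}(L,N).\]
Each $\Tor_b^A(\bA,N)$ is a twist of a subquotient of $N$, so its grade over $A$ is at least $j_A(N)$. The claim follows from Lemma \ref{lem.modz}(a), since $L$ preserves grade over $\bA$.

\noindent\textbf{Step 2:} If $z$ is regular in $M$, then $M$ preserves grade. Put $\bM=M/zM=M/Mz$. After filtering $N$, we may assume that $z$ either kills $N$ or acts injectively on it. In the first case $\Tor_i^A(M,N)\iso\Tor_i^{\bA}(\bM,N)$, and Lemma \ref{lem.modz}(a) gives the required bound.

In the second case, put $H=\Tor_i^A(M,N)$. Left multiplication by $z$ gives an exact sequence of right modules $0\to M\to M\to\bM\to 0$. By \eqref{eq.change}, $H/zH$ embeds in $\Tor_i^{\bA}(\bM,N/zN)$. The three parts of Lemma \ref{lem.modz} now give
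\[ j_A(H)\geq j_A(H/zH)-1\geq j_A(N/zN)-1\geq j_A(N).\]

\noindent\textbf{Step 3:} For general $M$, let $T$ be the ideal of all $x\in M$ with $z^ix=0$ for some $i$. If $z^mT=0$, then $T\cap z^mM=0$. So $T$ preserves grade by Step 1. In $M/T$, left multiplication by $z$ is injective. Hence $xz=z\tau(x)$ defines a surjective ring endomorphism $\tau$ of $M/T$. This ring is noetherian, so $\tau$ is injective and $z$ is regular in $M/T$. By Step 2, $M/T$ preserves grade, and therefore so does $M$.
\end{proof}

\begin{lemma}\label{lem.transverse}
Let $P$ be a reflexive ideal of $A$ with $P\not\subset zA$. Then $P\cap zA=Pz=zP$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem.admlift} and Proposition \ref{prop.maxorder}, Lemma \ref{lem.sides} applies to $A$. Let $x\in P\cap zA$ and $q\in P^*$. Then $qx\in A$ and $Pqx\subset Ax\subset zA$. Since $\bA$ is a domain, $qx\in Az$. Thus $P^*xz\inv\subset A$, and so $xz\inv\in P$. This proves $P\cap zA=Pz$. The other equality follows by symmetry.
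\end{proof}

We can now lift normal elements from $\bA$ to $A$.

\begin{theorem}\label{thm.lift}
If $\bA$ is admissible and factorial, then so is $A$.
\end{theorem}
\begin{proof}
We know that $A$ is admissible and hence a maximal order. By Lemma \ref{lem.sides}, it suffices to show that a nonzero reflexive ideal $P$ is principal as a right ideal. Replacing $P$ by $z^{-m}P$ for a suitable $m$, we may assume $P\not\subset zA$.

By Lemma \ref{lem.transverse}, $\bP=P/zP$ is a nonzero ideal of $\bA$. Its bidual is $f\bA$ for some normal element $f$. So $\bP=fJ$, where $J$ is an ideal of $\bA$ with $J^*=\bA$. The bimodules $\bP$ and $J$ differ only by a twist of the left action.

Apply $\Hom_A(P,-)$ to $0\to zP\to P\to\bP\to 0$. Using \eqref{eq.change}, we get an exact sequence of left modules
\[ \Ext^1_A(P,P)\to\Ext^1_{\bA}(\bP,\bP)\to\Ext^2_A(P,zP).\]
The first term is zero by Proposition \ref{prop.ext}. The last has grade at least $4$ by Lemma \ref{lem.est}(b). By Lemma \ref{lem.modz}(a), the middle term has grade at least $3$ over $\bA$, and so does its twist $\Ext^1_{\bA}(J,J)$. Proposition \ref{prop.codim2} gives $\Ext^1_{\bA}(J,\bA)=0$, that is,
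\[ \Ext^1_A(P,\bA)\iso\Ext^1_{\bA}(\bP,\bA)=0.\]

Next apply $\Hom_A(P,-)$ to $0\to A\xrightarrow{z}A\to\bA\to 0$. This gives an exact sequence
\[ P^*\xrightarrow{z}P^*\to\Hom_{\bA}(\bP,\bA)\to\Ext^1_A(P,A)\xrightarrow{z}\Ext^1_A(P,A)\to 0.\]
By Nakayama's lemma $\Ext^1_A(P,A)=0$. Hence $P^*/zP^*\iso\Hom_{\bA}(\bP,\bA)=\bA f\inv$, which is cyclic. By Nakayama's lemma again, $P^*=Aq$ for some nonzero $q\in Q$. Therefore $P=P^{**}=q\inv A$.
\end{proof}

Recall that $z_1,\hdots,z_n$ is a \emph{regular normalizing sequence} if each $z_i$ is regular and normal modulo $(z_1,\hdots,z_{i-1})$.

\begin{theorem}\label{thm.local}
Let $A$ be a noetherian local ring whose maximal ideal is generated by a regular normalizing sequence $z_1,\hdots,z_n$. Then $A$ is admissible and factorial.
\end{theorem}
\begin{proof}
If $n=0$, then $A$ is a division ring. Otherwise $A/z_1A$ is admissible and factorial by induction. By Lemma \ref{lem.perm}(c), $A$ is Auslander regular, so Theorem \ref{thm.lift} applies.
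\end{proof}

In particular, the $q$-commutative power series rings of \cite{LW} are factorial for all values of the parameters.

\section{Factoriality of some quantizations}\label{sec.quant}

The graded form of Theorem \ref{thm.lift} gives results about rings that are not local.

\subsection{Filtered and formal quantizations}

\begin{theorem}\label{thm.filt}
Let $A$ have a Zariskian filtration. If the graded ring $\gr A$ is admissible and factorial, then $A$ is factorial.
\end{theorem}
\begin{proof}
The Rees ring $\widetilde A$ is Auslander regular by Lemma \ref{lem.perm}(b), and $\widetilde A/z\widetilde A=\gr A$. By Theorem \ref{thm.lift}, $\widetilde A$ is factorial as a graded ring. Put $B=\widetilde A[z\inv]=A[z^{\pm1}]$. Then $B$ and $A$ are domains.

Let $I$ be a nonzero ideal of $A$. The bidual of the graded ideal $IB\cap\widetilde A$ is generated by a homogeneous normal element $uz^n$ with $u\in A$. Duals commute with the flat extensions $\widetilde A\subset B$ and $A\subset B$. Hence $I^{**}B=uB=Bu$. In degree zero this says $I^{**}=uA=Au$. The left bidual is handled in the same way.
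\end{proof}

Let $R=\kk[x_1,\hdots,x_n]$. A \emph{filtered quantization} of $R$ is a ring with a Zariskian filtration whose graded ring is $R$, with homogeneous variables. A \emph{formal quantization} is a flat, $\hbar$-adically complete $\kk\ps{\hbar}$-algebra $A$ with $A/\hbar A=R$. In both cases the commutator induces a Poisson bracket on $R$. An element $f\in R$ is \emph{Poisson normal} if $\{f,R\}\subset fR$.

\begin{corollary}\label{cor.quant}
Every filtered or formal quantization $A$ of $R$ is factorial. In the formal case, each nonzero reflexive ideal equals $\hbar^muA$, where $u$ is normal and its image in $R$ is nonzero and Poisson normal.
\end{corollary}
\begin{proof}
The filtered case follows from Example \ref{ex.poly} and Theorem \ref{thm.filt}. A formal quantization is noetherian with $\hbar\in J(A)$, so Lemma \ref{lem.perm}(c) and Theorem \ref{thm.lift} apply. If $u\notin\hbar A$ is normal, then $[u,A]\subset uA\cap\hbar A=\hbar uA$. So the image of $u$ is Poisson normal.
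\end{proof}

\subsection{Enveloping algebras}
For rings with a polynomial identity, factoriality takes the form used by Chatters and Jordan \cite{CJ}.

\begin{lemma}\label{lem.pi}
In a factorial PI domain, every nonzero prime ideal contains a nonzero prime ideal generated by a normal element.
\end{lemma}
\begin{proof}
A nonzero prime ideal contains a nonzero central element \cite[13.6.4]{MR}. This element is a product of normal elements that generate prime ideals, and the given prime contains one of them.
\end{proof}

\begin{corollary}\label{cor.env}
Let $\fg$ be a finite dimensional Lie algebra over $\kk$.
\begin{enumerate}
\item The algebra $U(\fg)$ is factorial.
\item If $\kk$ has positive characteristic, then every height one prime of $U(\fg)$ is generated by a semi-invariant.
\item If $\fg=[\fg,\fg]$, then the center of $U(\fg)$ is a unique factorization domain.
\end{enumerate}
\end{corollary}
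\begin{proof}
Part (a) follows from Corollary \ref{cor.quant} and the Poincar\'e-Birkhoff-Witt theorem. Let $u\neq 0$ be normal and let $x\in\fg$. Then $[x,u]\in uU(\fg)$ has degree at most that of $u$, so $[x,u]=\lambda(x)u$ for a scalar $\lambda(x)$. Thus $u$ is a semi-invariant, and $\lambda$ vanishes on $[\fg,\fg]$.

In positive characteristic $U(\fg)$ is finite over its center, so (b) follows from Lemma \ref{lem.pi}. In (c), every normal element is central. Unique factorization of normal elements is then unique factorization in the center.
\end{proof}

Part (c) applies to every finite dimensional simple Lie algebra in every characteristic, including those of Cartan type.

\subsection{Deformations of skew polynomial rings}

\begin{corollary}\label{cor.skew}
Let $A$ be $\NN$-filtered with $\gr A=\kk_{q_{ij}}[x_1,\hdots,x_n]$, where the $x_i$ have positive degree and the $q_{ij}\in\kk^\times$ are arbitrary. Then $A$ is factorial. In particular, $\cO_q(M_n)$ is factorial for all $q\in\kk^\times$.
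\end{corollary}
\begin{proof}
Skew polynomial rings are Auslander regular by Lemma \ref{lem.perm}(a). The variables form a regular normalizing sequence in the graded radical. By induction and Theorem \ref{thm.lift}, $\gr A$ is admissible and factorial, so Theorem \ref{thm.filt} applies.

For $\cO_q(M_n)$, assign degree $ij$ to $x_{ij}$. If $i<j$ and $\ell<m$, then $x_{im}x_{j\ell}$ has smaller degree than $x_{i\ell}x_{jm}$. The associated graded ring is therefore a skew polynomial ring.
\end{proof}

\section{Factoriality of Iwasawa algebras}\label{sec.iwasawa}

Let $G$ be a torsion-free compact $p$-adic analytic group of dimension $d$. Such a group is pro-$p$. Let $\cO$ and $k$ be as in Theorem \ref{thm.B}, and put $\Omega=k\ps{G}$. The rings $\Omega$ and $\cO\ps{G}$ are noetherian and local, and $\Omega$ is an Auslander regular domain \cite{Ve1,ABr2}; see also \cite{ABr1}.

Choose an open normal uniform subgroup $U$ of $G$, and let $\fn$ be the maximal ideal of $k\ps{U}$. The $\fn$-adic graded ring of $k\ps{U}$ is $R=k[x_1,\hdots,x_d]$ \cite[Ch.~7]{DDMS}. The ideals $\fn^i\Omega$ form a complete filtration of $\Omega$, and $\gr\Omega$ is a crossed product of $R$ by $G/U$. For every $\Omega$-module $N$ we have $\Ext^i_\Omega(N,\Omega)\iso\Ext^i_{k\ps{U}}(N,k\ps{U})$ \cite[\S 5]{ABr2}.

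\begin{lemma}\label{lem.omega}
The ring $\Omega$ is admissible.
\end{lemma}
\begin{proof}
Projective modules are free because $\Omega$ is local. The ring $\gr\Omega$ is finite over its central subring $Z=R^{G/U}$. Lemma \ref{lem.perm}(b), applied to $k\ps{U}$, gives
\[ j_\Omega(N)=d-\dim_Z\gr N\]
for every module $N$ with a good filtration.

Let $M$ be a factor ring of $\Omega$, with the quotient filtration. Choose a filtered free resolution $L_\bullet\to N$ such that $\gr L_\bullet$ resolves $\gr N$. The complex $M\otimes_\Omega L_\bullet$ has graded complex $\gr M\otimes_{\gr\Omega}\gr L_\bullet$. So $\Tor_i^\Omega(M,N)$ has a good filtration whose graded module is a subquotient of $\Tor_i^{\gr\Omega}(\gr M,\gr N)$. Since $Z$ acts centrally on $\gr M$, this last module is killed by the annihilator of $\gr N$ in $Z$. Hence $M$ preserves grade. The other side is symmetric.
\end{proof}

\begin{lemma}\label{lem.torrigid}
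Let $M$ be a right and $N$ a left $\Omega$-module. If $\Tor_1^\Omega(M,N)=0$, then $\Tor_i^\Omega(M,N)=0$ for all $i\geq 1$.
\end{lemma}
\begin{proof}
We work with profinite modules and completed tensor products \cite{Bru}. Let $G$ act on $X=M\widehat\otimes_k N$ by $g(m\otimes n)=mg\inv\otimes gn$. The map $m\otimes g\mapsto mg\otimes g$ identifies the corresponding action on $M\widehat\otimes_k\Omega$ with the action on the second factor alone. So if $L_\bullet\to N$ is a resolution by free modules of finite rank, then $M\widehat\otimes_k L_\bullet$ is a projective resolution of $X$. Its complex of coinvariants is $M\otimes_\Omega L_\bullet$. Thus $H_i(G,X)\iso\Tor_i^\Omega(M,N)$.

Let $F\to X$ be a projective cover with kernel $K$. Since $\Omega$ is local, $F_G\to X_G$ is an isomorphism, and so $K_G\iso H_1(G,X)=0$. By the topological Nakayama lemma, $K=0$. So $X$ is projective and its higher homology vanishes.
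\end{proof}

\begin{proposition}\label{prop.rigid}
Let $P$ be a nonzero reflexive ideal of an admissible local ring $A$. Suppose that, for every left module $N$, the vanishing of $\Tor_1^A(P,N)$ implies that of $\Tor_i^A(P,N)$ for all $i\geq 1$. Then $P$ is generated by a normal element.
\end{proposition}
\begin{proof}
Let $F_\bullet\to P$ be a free resolution of right modules. Put $D=\coker(F_0^*\to F_1^*)$ and $E=\Ext^1_A(P,A)$. Let $B$ and $N$ be the image and cokernel of $F_1^*\to F_2^*$. We have exact sequences
\[ 0\to E\to D\to B\to 0,\qquad 0\to B\to F_2^*\to N\to 0.\]
The kernel of the composite $P\otimes D\to P\otimes B\to P\otimes F_2^*$ is $\Ext^1_A(P,P)$, which is zero by Proposition \ref{prop.ext}. The first map is surjective. It is therefore bijective, and the second map is injective.

The injectivity says that $\Tor_1^A(P,N)=0$. By hypothesis, $\Tor_1^A(P,B)=\Tor_2^A(P,N)=0$. The bijectivity then gives $P\otimes E=0$, so $E=0$ because $A$ is local. Thus $D\iso B$ and $\Tor_1^A(P,D)=0$. Tensoring the exact sequence $0\to P^*\to F_0^*\to F_1^*\to D\to 0$ with $P$ now shows that
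\[ P\otimes P^*\to P\otimes F_0^*\to P\otimes F_1^*\]
is exact. In other words, $P\otimes P^*\to\Hom_A(P,P)$ is surjective. By the dual basis lemma $P$ is projective, hence free of rank one. Lemma \ref{lem.sides} completes the proof.
\end{proof}

\begin{theorem}\label{thm.iwasawa}
The rings $k\ps{G}$ and $\cO\ps{G}$ are factorial.
\end{theorem}
\begin{proof}
For $\Omega=k\ps{G}$, combine Lemmas \ref{lem.omega} and \ref{lem.torrigid} with Propositions \ref{prop.maxorder} and \ref{prop.rigid}. A uniformizer of $\cO$ is a regular central element in the radical of $\cO\ps{G}$, with factor ring $\Omega$. The second case follows from Lemma \ref{lem.perm}(c) and Theorem \ref{thm.lift}.
\end{proof}

Consequently every characteristic ideal in the sense of \cite{CSS} has a normal generator, unique up to a unit. The same is true of annihilators. Recall that a module is \emph{pseudo-null} if its grade is at least $2$.

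\begin{corollary}
Let $M$ be a module over $k\ps{G}$ or $\cO\ps{G}$ with no nonzero pseudo-null submodule. Then the annihilator of $M$ is zero or is generated by a normal element.
\end{corollary}
\begin{proof}
Suppose $M$ is a right module with annihilator $I\neq 0$. Over an Auslander regular ring, $I^{**}/I$ is pseudo-null \cite{Bj}. For $m\in M$, the submodule $mI^{**}$ is a quotient of $I^{**}/I$ and is therefore zero. So $I=I^{**}$, and Theorem \ref{thm.iwasawa} applies.
\end{proof}

\section{Some remarks and questions}\label{sec.rm}

We first return to reflections. Factoriality gives a counterpart of \cite[Lemma 2.2]{GVW} that needs neither a grading nor a choice of coordinates.

\begin{corollary}
Let $A$ be a factorial local algebra over a field containing a primitive $m$th root of unity. Let $g$ be an algebra automorphism of order $m>1$ such that $g(a)-a\in P$ for all $a$, where $P$ is a proper reflexive ideal. Then $P=yA$ for a normal eigenvector $y$ of $g$, and $A=\bigoplus_{i=0}^{m-1}y^iA^{\langle g\rangle}$.
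\end{corollary}
\begin{proof}
Let $\fm$ be the maximal ideal. The ideal $P$ is principal and $g$-stable, so it contains an eigenvector $y\notin P\fm$, say with eigenvalue $\xi$. Then $P=yA$, and $y$ is normal by Lemma \ref{lem.sides}. The automorphism $g$ acts on $y^iA/y^{i+1}A$ by $\xi^i$, and $\bigcap_i y^iA=0$. Hence $\xi$ has order $m$, and for $0\leq i<m$ the $\xi^i$-eigenspace is $y^iA^{\langle g\rangle}$.
\end{proof}

\begin{remark}
Reflexive ideals cannot be replaced by height one primes in Theorem \ref{thm.B}. If $G$ is open and torsion-free in $SL_2(\ZZ_p)$, then the maximal ideal of $\FF_p\ps{G}$ is its only nonzero prime \cite{AWZ1}. This ideal has height one and is not principal.
\end{remark}

\begin{remark}
The rigidity of $\Tor$ in Lemma \ref{lem.torrigid} holds over commutative regular local rings, but it fails in the setting of Theorem \ref{thm.A}. Let $A$ be the completion of the homogenized enveloping algebra of $\mathfrak{sl}_2(\mathbb C)$, with homogenizing variable $z$. This is a regular local ring. Let $M=\mathbb C\ps{z}$, on which $\mathfrak{sl}_2$ acts as zero. Then $\Tor^A(M,M)$ is computed by the Chevalley-Eilenberg complex over $\mathbb C\ps{z}$ with its differential multiplied by $z$. So $\Tor_2^A(M,M)=0$, while $\Tor_3^A(M,M)\neq 0$.
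\end{remark}

Proposition \ref{prop.rigid} shows that every admissible local ring of global dimension at most three is factorial, because its reflexive modules have projective dimension at most one. In higher dimension our proofs need either a normal element with regular factor ring or a diagonal action.

\begin{question}
Is every admissible local ring factorial? Is every noetherian Artin-Schelter regular algebra factorial?
\end{question}

Theorem \ref{thm.iwasawa} reduces the classification of reflexive ideals in Iwasawa algebras to a question about single elements.

\begin{question}
For an arbitrary torsion-free compact $p$-adic analytic group $G$, can the normal elements of $\cO\ps{G}$ be described in terms of the abelian normal subgroups of $G$?
\end{question}

\end{document}
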